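# Lehmer's problem in short intervals: the optimal range

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $L(N,q)$ count the integers $n\le N$ whose inverse modulo $q$ has the opposite parity to $n$. For prime $q$ we prove that $L(N,q)\sim N/2$ whenever $\log N/\log\log q\to\infty$, and that this range is best possible. The main step is an equidistribution theorem for modular inverses to an arbitrary modulus. It gives cancellation in incomplete Kloosterman sums far below the previous limit $N=\exp((\log q)^{2/3})$. The same argument improves Walfisz's error terms for the sums of $\sigma(n)$ and $\varphi(n)$.

## 1. Introduction

For $(n,q)=1$ let $\bar n\in[1,q-1]$ be the inverse of $n$ modulo $q$. A star on a sum restricts it to integers coprime to $q$, and $e(t)=e^{2\pi it}$. For odd $q$ put
$$L(N,q)=\#\{n\le N:\ (n,q)=1,\ n+\bar n\text{ odd}\}.$$
The short-interval form of D. H. Lehmer's problem asks when
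$$L(N,q)\sim\frac{\varphi(q)}{2q}N.\tag{1.1}$$

### Previous results

Zhang treated the complete interval. Zheng obtained the error term $O(q^{1/2}\tau(q)\log^2q)$ for every $N<q$ (see [Sh2] for both). Shen [Sh1] proved (1.1) for $N\ge q^\varepsilon$ when $q$ is squarefree and sufficiently smooth. For prime $q$ and $0<\delta<1/4$, the main theorem of Shen [Sh2] gives the error term $O_\delta(N(\log q)^{-\delta})$ in the range
$$N\ge q^{1/2}\exp\big(-(\log q)^{1/2-2\delta}\big).$$

More can be deduced, through the Erdős–Turán inequality, from known bounds for $S=\sum^*_{n\le N}e(a\bar n/q)$ with $(a,q)=1$. Building on Karatsuba [Ka] and Korolev [Ko1], Bourgain and Garaev [BG1, BG2] proved
$$S\ll N\frac{(\log\log q)^3\log q}{(\log N)^{3/2}}\quad(q\text{ prime}),\qquad S\ll_\varepsilon N\frac{(\log\log q)^{O_\varepsilon(1)}}{(\log q)^{1/2}}\quad(\text{any }q,\ N>q^\varepsilon).\tag{1.2}$$
Korolev [Ko2, Ko3] gave refinements for prime $q$. All these bounds need $\log N>(\log q)^{2/3}$, and $2/3$ has remained the best known exponent (see the introductions of [GS] and [SS]). In the other direction, Garaev and Shparlinski [GS] showed that $|S|\gg N$ can occur for prime $q$ with $N\asymp(\log q)^A$, for any fixed $A>1$.

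### New results

Throughout, $q\ge16$, $(\log q)^2\le N\le q$, and
$$D=\log\log q,\qquad u=\frac{\log N}{\log\log q}.$$
Implied constants are absolute unless indicated.

**Theorem 1.** *For every odd $q$,*
$$L(N,q)=\frac{\varphi(q)}{2q}N+O\Big(N\frac{(\log u)^2}{u}\Big).$$
*In particular, (1.1) holds for prime $q$ whenever $\log N/\log\log q\to\infty$. It holds for all odd $q$ whenever $\log N\ge(\log\log q)^{2+\varepsilon}$.*

The range for primes cannot be enlarged. Let $\rho$ be Dickman's function.

**Theorem 2.** *For every fixed $A\ge2$ there are infinitely many primes $q$ such that*
$$L(N,q)\ge\Big(\frac12+\frac{\rho(3A)}5\Big)N\qquad\text{for }N=(\log q)^A.$$

Theorem 1 follows from a general equidistribution theorem.

**Theorem 3.** *For every $q$, every $a$ coprime to $q$, and every arc $I\subset\mathbb R/\mathbb Z$,*
$$\sideset{}{^*}\sum_{n\le N}\big(1_I(a\bar n/q)-|I|\big)\ll N\frac{(\log u)^2}{u},\qquad \sideset{}{^*}\sum_{n\le N}e(a\bar n/q)\ll N\frac{(\log u)^2}{u}.$$

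By [GS], the range $u\to\infty$ in which these bounds are nontrivial is also optimal. For $N\ge q^\varepsilon$ the error in Theorems 1 and 3 is $O_\varepsilon(N(\log\log q)^3/\log q)$. The exponent of $\log q$ saved is thus $1$, against $\delta<1/4$ in [Sh2] and $1/2$ in (1.2). The saving is still only logarithmic. For $N>q^{1/2+\varepsilon}$, and for special moduli in suitable ranges, smaller error terms were already known.

The proof also applies to the real phase $T/n$.

**Theorem 4.** *For $T\ge16$,*
$$\sum_{n\le T}\sigma(n)=\frac{\pi^2}{12}T^2+O\big(T(\log\log T)^4\big),\qquad \sum_{n\le T}\varphi(n)=\frac3{\pi^2}T^2+O\big(T(\log\log T)^4\big).$$

The previous error terms were $O(T(\log T)^{2/3})$ for $\sigma$ (Walfisz [Wa]) and $O(T(\log T)^{2/3}(\log\log T)^{1/3})$ for $\varphi$ (Liu [Li], refining [Wa]).

### Method

Write $n=yxz$, where $x<z$ are the two largest prime factors of $n$. A positive integer below $q$ has $O(\log q)$ prime factors. This alone shows that the points $c\,\overline{xz}/q$ cannot concentrate at scale $1/x$ by more than a power of $\log q$.

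We test this fact against a Riesz product. The product has one factor for each $y$ in a sparse random family with a small common multiple. Taking logarithms reduces the loss to $O(\log\log q)$, and this loss is shared among all the factors.

Sorting integers by their prime factors follows [Ka] and [BG1]. The use of Riesz products is modelled on the proofs of Rudin's inequality and Chang's lemma [Ch]. It replaces the repeated use of Hölder's inequality in Karatsuba's method.

**Notation.** The letters $p,x,z$ denote primes, $\mathbb E$ denotes an average, and $\|t\|$ is the distance from $t$ to $\mathbb Z$. Integrals without limits are over $\mathbb R/\mathbb Z$. For a trigonometric polynomial $\Phi$ put $\|\Phi\|_A=\sum_h|\widehat\Phi(h)|$. This norm is submultiplicative, and is unchanged by $\theta\mapsto m\theta$ for integers $m\geq 1$.

## 2. Decomposition into cells

Theorems 1 and 3 are trivial for bounded $u$. In Sections 2–5 we therefore assume that $u$, and hence $N$, is large. Put $\xi(n)=a\bar n/q\in\mathbb R/\mathbb Z$. For $m,n$ coprime to $q$,
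$$m\,\xi(mn)=\xi(n).\tag{2.1}$$

Let $\Delta=(\log N)^{-2}$ and $W=(\log N)^{14}$. For $P=W(1+\Delta)^j<N$ with $j=0,1,2,\dots$, the *block at $P$* is the set of primes $p\nmid q$ in $(P,(1+\Delta)P]$. There are $O(\log^3N)$ blocks, and each has $\sum 1/p\le2\Delta$. Call the block at $P$ *thick* if it has at least $\Delta^2P$ elements.

A *cell* is a set
$$\mathcal C=\{s\,p_1\cdots p_d\,xz:\ p_i\in\mathcal P_i,\ x\in\mathcal X,\ z\in\mathcal Z\},\qquad d\ge0,$$
with the following properties:

- $s\le N^{1/4}$ is a fixed $W$-smooth integer coprime to $q$;
- $\mathcal P_1,\dots,\mathcal P_d,\mathcal X,\mathcal Z$ are thick blocks, at $P_1<\dots<P_d<H<Z$ respectively;
- $\mathcal C\subset(N^{1/2},N]$.

By unique factorization, each element of a cell has exactly one such representation, and distinct cells are disjoint. Note that $d\le\log N$ and $H\le N^{1/2}$.

**Lemma 1.** *Let $y\ge2$.*

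*(a) There are $O(N\log y/\log N)$ integers $n\le N$ whose $y$-smooth part exceeds $N^{1/4}$.*

*(b) There are $O(N\log y/\log N)$ integers $n\le N$ with at most one prime factor greater than $y$, counted with multiplicity.*

*(c) All but $O(N/u)$ of the integers $n\le N$ coprime to $q$ lie in a cell.*

*Proof.* (a) The logarithms of the $y$-smooth parts of the integers $n\le N$ sum to at most $N\sum_{p\le y}\log p/(p-1)\ll N\log y$.

(b) Apart from the integers in (a), these have the form $s$ or $sp$ with $s\le N^{1/4}$ and $s$ $y$-smooth. Their number is
$$\ll\frac N{\log N}\sum_s\frac1s\le\frac N{\log N}\prod_{p\le y}\Big(1-\frac1p\Big)^{-1}\ll\frac{N\log y}{\log N}.$$

(c) Discard the integers in (a) and (b) with $y=W$. There are $O(N/u)$ of them, since $\log W\le14D$.

Next discard the integers divisible by a prime in a block that is not thick. Also discard those divisible by $pp'$ with $p,p'$ in the same block, possibly equal. Each block accounts for $O(\Delta^2N)$ such integers, so there are $O(N/\log N)$ in total.

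Each remaining $n$ lies in a product set with the first two properties of a cell. Its elements differ from $n$ by a factor of at most $(1+\Delta)^{\log N}\le e^{1/\log N}$. So it is a cell unless $n\le2N^{1/2}$ or $n>Ne^{-1/\log N}$. This excludes a further $O(N/\log N)$ integers. ∎

## 3. Two lemmas on trigonometric polynomials

**Lemma 2 (non-concentration).** *Let $\mathcal X,\mathcal Z,H$ belong to a cell, and let $b\ge1$ be coprime to $q$. For every trigonometric polynomial $\Psi$ of degree at most $H$,*
$$\Big|\mathop{\mathbb E}_{x\in\mathcal X,\,z\in\mathcal Z}\Psi(\xi(bxz))\Big|^2\ll(\log q)^5\int|\Psi|^2.$$

*Proof.* Let $\chi$ be the indicator of the arc $\|\theta\|\le1/(8H)$. Then $\widehat\chi(h)\gg1/H$ for $|h|\le H$. For any points $\theta_z$, Parseval's identity applied to $\sum_z\chi(\theta-\theta_z)$ gives the standard bound
$$\sum_{|h|\le H}\Big|\sum_ze(h\theta_z)\Big|^2\ll H\,\#\Big\{(z,z'):\|\theta_z-\theta_{z'}\|\le\frac1{4H}\Big\}.$$
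Expand $\Psi$ in its Fourier series and apply Cauchy–Schwarz in $x$ and $h$. This gives
$$\big|\mathbb E_{x,z}\Psi(\xi(bxz))\big|^2\ll H\,\Pi\int|\Psi|^2,\tag{3.1}$$
where $\Pi$ is the proportion of triples $(x,z,z')\in\mathcal X\times\mathcal Z^2$ with
$$\|\xi(bxz)-\xi(bxz')\|\le\frac1{4H}.\tag{3.2}$$

Fix $z\ne z'$. Both are at most $q$, so $w=q\|\xi(bz)-\xi(bz')\|$ is an integer with $1\le w\le q/2$. Suppose that (3.2) holds, and write its left side as $j/q$ with $j$ an integer. Since $x\le2H$, we have $xj/q\le1/2$. Then (2.1) gives $w=xj$, so $x\mid w$. This leaves $O(\log q)$ choices for $x$. As both blocks are thick,
$$\Pi\ll\frac1{|\mathcal Z|}+\frac{\log q}{|\mathcal X|}\ll\frac{\log q}{\Delta^2H}\le\frac{(\log q)^5}{H}.\qquad∎$$

For a finite set $\mathcal A$ of primes with product $L_{\mathcal A}$, define
$$\Phi^{\mathcal A}(\theta)=\prod_{p\in\mathcal A}\Phi(\theta L_{\mathcal A}/p).$$
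The next lemma says that the factors are nearly independent when $\mathcal A$ is random.

**Lemma 3.** *Let $\Phi\ge0$ be a trigonometric polynomial of degree at most $R$, where $R\ge2$. Let $\mathcal P$ be a finite set of at least $2k$ primes, and let $\mathcal A$ be a uniformly random $k$-element subset. Then*
$$\mathbb E\int\Phi^{\mathcal A}\le\Big(\widehat\Phi(0)+\epsilon\sum_{h\ne0}|\widehat\Phi(h)|\Big)^k,\qquad\epsilon=\frac{3\log R}{|\mathcal P|}.$$

*Proof.* Draw the elements $p_1,\dots,p_k$ of $\mathcal A$ one at a time. The integral is the sum of $\prod_j\widehat\Phi(h_j)$ over the tuples with $\sum_jh_jL_{\mathcal A}/p_j=0$. Reducing this relation modulo $p_j$ shows that $p_j\mid h_j$ for every $j$.

Fix a tuple $(h_j)$ with all $|h_j|\le R$. If $h_j\ne0$, it has at most $\log R/\log2$ prime factors. At least $|\mathcal P|/2$ primes are available at each draw. Given the earlier draws, the probability that $p_j\mid h_j$ is therefore at most $\epsilon$. So the tuple satisfies the relation with probability at most $\epsilon^{\#\{j:h_j\ne0\}}$. Summing over all tuples proves the lemma. ∎

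## 4. Equidistribution in one cell

Define the discrepancy of a cell by
$$\operatorname{disc}(\mathcal C)=\sup_I\big|\mathbb E_{n\in\mathcal C}1_I(\xi(n))-|I|\big|,$$
where $I$ runs over arcs. For $2\le V\le H$ put
$$\eta(\mathcal C,V)=\min\Bigg\{1,\ \frac{D\log u}{\log V}+\sqrt D\,\prod_{i=1}^d\min\Big(1,\frac{24\,i^{3/2}\log P_i}{\log V}\Big)^{1/2}\Bigg\}.$$

**Proposition 4.** *For every cell and every $2\le V\le H$, we have $\operatorname{disc}(\mathcal C)\ll\eta(\mathcal C,V)$.*

Only the case $V=H$ is needed for Theorems 1 and 3.

*Proof.* **Step 1: reduction to polynomials.** Put $J=\lfloor u\rfloor$ and $B=\log u$. For each arc $I$ there are real trigonometric polynomials $S^-\le1_I\le S^+$ of degree at most $J$ with $\int S^\pm=|I|\pm1/(J+1)$. These are Selberg's polynomials [Mo, Chapter 1].

Their Fourier coefficients differ from those of $1_I$ by at most $1/(J+1)$, so $\|S^\pm\|_A\ll B$. The Fourier partial sums of $1_I$ are uniformly bounded, so also $\|S^\pm\|_\infty\ll1$. Finally $1/J\ll D/\log V$. It therefore suffices to bound $\mathbb E_{n\in\mathcal C}F(\xi(n))$ for real trigonometric polynomials $F$ with
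$$\int F=0,\qquad|F|\le1,\qquad\deg F\le u,\qquad\|F\|_A\le B.$$

Put
$$k_i=\Big\lfloor\frac{\log V}{12\,i^{3/2}\log P_i}\Big\rfloor\qquad(1\le i\le d).$$
These integers are nonincreasing. Let $k_1,\dots,k_r$ be the positive ones. Set $K_i=k_i\cdots k_r$, $K_{r+1}=1$ and $K=K_1$. Since $\lfloor t\rfloor\ge t/2$ for $t\ge1$,
$$\frac1K\le\prod_{i=1}^d\min\Big(1,\frac{24\,i^{3/2}\log P_i}{\log V}\Big).$$
So it is enough to prove
$$\big|\mathbb E_{n\in\mathcal C}F(\xi(n))\big|\ll\frac{BD}{\log V}+\sqrt{\frac DK}.\tag{4.1}$$
This is trivial if $K<4D$. Assume that $K\ge4D$, so that $r\ge1$, and put
$$\lambda=\min\Big(\sqrt{\frac DK},\ \frac{\log V}{300BK}\Big)\le\frac12.$$

**Step 2: a random Riesz product.** For $i\le r$ choose independent, uniformly random $k_i$-element subsets $\mathcal A_i\subset\mathcal P_i$. Note that $|\mathcal P_i|\ge\Delta^2W=(\log N)^{10}\ge2k_i$. Let $L$ be the product of all the chosen primes. Then
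$$\log L\le2\sum_{i\le r}k_i\log P_i\le\frac{\zeta(3/2)}6\log V<\frac12\log V.\tag{4.2}$$

Define $\Psi_{r+1}=1+\lambda F$ and $\Psi_i=(\Psi_{i+1})^{\mathcal A_i}$ for $i=r,\dots,1$. Each $\Psi_i$ is a product of $K_i$ integer dilates of $1+\lambda F$, and is positive. In particular,
$$\Psi_1(\theta)=\prod_{y\in\mathcal Y}\big(1+\lambda F(\theta L/y)\big),\qquad\mathcal Y=\{p_1\cdots p_r:p_i\in\mathcal A_i\},\quad|\mathcal Y|=K.\tag{4.3}$$

Since $\sum_{p\in\mathcal A_i}1/p\le1$, we have $\deg\Psi_i\le L_{\mathcal A_i}\deg\Psi_{i+1}$. By (4.2) and $u\le\log N\le H^{1/2}$, every $\Psi_i$ has degree at most $uL\le H$.

**Step 3: its mean square.** Put $\Phi_i=\Psi_i^2$ and $M_i=\int\Phi_i$, so that $\Phi_i=(\Phi_{i+1})^{\mathcal A_i}$. We claim that
$$\mathbb E\log M_1\le K\Big(\lambda^2+\frac{18\lambda B}{\log N}\Big).\tag{4.4}$$

For $1\le i\le r$ we have
$$\|\Phi_{i+1}\|_A\le(1+\lambda B)^{2K_{i+1}},\qquad M_{i+1}\ge(1-\lambda)^{2K_{i+1}}\ge e^{-4\lambda K_{i+1}}.$$
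Hence $\|\Phi_{i+1}\|_A\le e^{t_i}M_{i+1}$, where $t_i=6\lambda BK_{i+1}$. Now $K_{i+1}\le K/k_1\le24K\log P_1/\log V$, so the choice of $\lambda$ gives $t_i\le\frac12\log P_1$.

Condition on $\mathcal A_{i+1},\dots,\mathcal A_r$, and apply Lemma 3 with $R=2H\le N$. Here $\epsilon\le3(\log N)^5/P_1$, and
$$\mathbb E_{\mathcal A_i}M_i\le M_{i+1}^{k_i}\big(1+\epsilon(e^{t_i}-1)\big)^{k_i}.$$
Take logarithms, and use Jensen's inequality together with $e^{t_i}-1\le t_ie^{t_i}\le t_iP_1^{1/2}$. After averaging and dividing by $K_i$, we get
$$\frac{\mathbb E\log M_i}{K_i}\le\frac{\mathbb E\log M_{i+1}}{K_{i+1}}+6\lambda B\epsilon P_1^{1/2}\le\frac{\mathbb E\log M_{i+1}}{K_{i+1}}+\frac{18\lambda B}{(\log N)^2}.$$
The last step uses $P_1\ge W$. Since $r\le\log N$ and $M_{r+1}\le1+\lambda^2$, summing over $i$ proves (4.4).

**Step 4: conclusion.** Fix $p_i\in\mathcal P_i$ for $r<i\le d$, and put $m=sp_{r+1}\cdots p_d$. By (2.1),
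$$(L/y)\,\xi(mLxz)=\xi(myxz)\qquad(y\in\mathcal Y).$$
Insert this in (4.3) and use $\log(1+t)\ge t-t^2$ for $|t|\le1/2$. This gives
$$\lambda\sum_{y\in\mathcal Y}F(\xi(myxz))\le\lambda^2K+\log\Psi_1(\xi(mLxz)).$$
Average over $x$ and $z$. By Jensen's inequality and Lemma 2 with $b=mL$,
$$\lambda\sum_{y\in\mathcal Y}\mathbb E_{x,z}F(\xi(myxz))\le\lambda^2K+\frac12\log M_1+O(D).$$

Now average over the sets $\mathcal A_i$ and over $p_{r+1},\dots,p_d$. Every product $p_1\cdots p_r$ with $p_i\in\mathcal P_i$ is equally likely to lie in $\mathcal Y$. The left side therefore becomes $\lambda K\,\mathbb E_{n\in\mathcal C}F(\xi(n))$. By (4.4),
$$\mathbb E_{n\in\mathcal C}F(\xi(n))\le\frac32\lambda+\frac{9B}{\log N}+O\Big(\frac D{\lambda K}\Big).$$
By the choice of $\lambda$, the right side is $O(\sqrt{D/K}+BD/\log V)$. The same argument applies to $-F$, and (4.1) follows. ∎

## 5. Proofs of Theorems 3 and 1

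For primes $p_1<\dots<p_d\le y$ put
$$w_y(p_1,\dots,p_d)=\prod_{i=1}^d\Big(\frac{48\,i^{3/2}\log p_i}{\log y}\Big)^{1/2}.$$
Mertens' estimate gives $\sum_{p\le y}p^{-1}\sqrt{\log p}\ll\sqrt{\log y}$. So for an absolute constant $C$, uniformly in $y\ge2$,
$$\sum_{d\ge0}(d+2)\sum_{p_1<\dots<p_d\le y}\frac{w_y(p_1,\dots,p_d)}{p_1\cdots p_d}\le\sum_{d\ge0}(d+2)\frac{(d!)^{3/4}C^d}{d!}\ll1.\tag{5.1}$$

**Lemma 5.** *With $H=H(\mathcal C)$, we have $\sum_{\mathcal C}|\mathcal C|\,\eta(\mathcal C,H)\ll N(\log u)^2/u$.*

*Proof.* Regard the sum as a sum over the integers $n=sp_1\cdots p_dxz$ lying in cells. By Lemma 1(b), those with $x\le\log q$ contribute $O(N/u)$. For the others we use $\log H\ge\frac12\log x$, which gives
$$\eta(\mathcal C,H)\le\frac{2D\log u}{\log x}+\sqrt D\,w_x(p_1,\dots,p_d).$$

For the first term, split into the $O(\log u)$ ranges $2^{j-1}D<\log x\le2^jD$ with $j\ge1$. By Lemma 1(b), the $j$th range contains $O(2^jN/u)$ integers $n$. The total is $O(N(\log u)^2/u)$.

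For the second term, note that $z^{d+2}\ge n/s>N^{1/4}$. Given $s,p_1,\dots,p_d,x$, Chebyshev's bound shows that the number of possible $z$ is
$$\ll\frac{(d+2)N}{sp_1\cdots p_dx\log N}.$$
By (5.1), the second term contributes
$$\ll\frac{N\sqrt D}{\log N}\sum_{s\ W\text{-smooth}}\frac1s\sum_{\log q<x\le N}\frac1x\ll\frac{N\sqrt D\,\log W\log u}{\log N}\ll N\frac{\log u}{u}\cdot\frac{\log\log N}{\sqrt D}.$$
Finally, $\log\log N=\log u+\log D\ll\sqrt D\log u$. ∎

**Proof of Theorem 3.** The first bound follows from Lemma 1(c), Proposition 4 with $V=H$, and Lemma 5. The second follows from the first by partial summation (Koksma's inequality). ∎

**Proof of Theorem 1.** Let $g$ be the $1$-periodic function equal to $1$ on $[0,\frac12)$ and to $-1$ on $[\frac12,1)$. The least positive residue of $\bar2\bar n$ modulo $q$ is $\bar n/2$ if $\bar n$ is even, and $(\bar n+q)/2$ otherwise. Hence $(-1)^{\bar n}=g(\bar2\bar n/q)$. By Theorem 3,
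$$\sideset{}{^*}\sum_{n\le N}(-1)^{n+\bar n}=2\sideset{}{^*}\sum_{n\le N/2}g(\bar4\bar n/q)-\sideset{}{^*}\sum_{n\le N}g(\bar2\bar n/q)\ll N\frac{(\log u)^2}u.$$
Also
$$L(N,q)=\frac12\sideset{}{^*}\sum_{n\le N}\big(1-(-1)^{n+\bar n}\big).\tag{5.2}$$
It remains to show that $\sum^*_{n\le N}1=N\varphi(q)/q+O(N/u)$.

Let $q_1$ be the product of the primes $p\mid q$ with $p\le(\log q)^2$. The fundamental lemma of the sieve [IK, Chapter 6], with level $N^{1/2}$, gives
$$\#\{n\le N:(n,q_1)=1\}=N\frac{\varphi(q_1)}{q_1}\big(1+O(e^{-u/4})\big)+O(N^{1/2}).$$
The other prime factors of $q$ have $\sum1/p\ll1/\log q\le1/u$. Replacing $q_1$ by $q$ therefore changes both the count and the main term by $O(N/u)$.

The last assertion of the theorem follows from $\varphi(q)/q\gg1/\log\log q$. ∎

## 6. Proof of Theorem 2

We prescribe $q$ modulo the smooth integers so that they are biased, and then average over $q$ to remove the contribution of the other integers. Compare the lower bounds in [GS]. In this section $o(1)$ may depend on $A$.

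**Primes in progressions.** We use two classical facts [Da, Chapters 14 and 20], with absolute constants $c_0,c_1>0$.

1. For $R\ge3$, the $L$-functions of the real primitive characters of conductor at most $R$ have between them at most one real zero greater than $1-c_0/\log R$.
2. For $k\le\exp(\sqrt{\log Q})$ and $(b,k)=1$,
$$\sum_{\substack{p\le Q\\p\equiv b\ (k)}}\log p=\frac Q{\varphi(k)}+O\big(Q^\beta+Qe^{-c_1\sqrt{\log Q}}\big).$$
Here $\beta$ is the largest real zero of the $L$-functions of the real characters modulo $k$.

Following Maier [Ma], we note that there are arbitrarily large $R$ for which the functions in (1) have no real zero greater than $1-c_0/(2\log R)$. Indeed, if $R_0$ has such a zero $\beta$, define $R>R_0$ by $\beta=1-c_0/(2\log R)$ and apply (1).

Take such an $R$, and put $Q=\exp(\log^2R)$. By (2), uniformly for $\log k\le(\log Q)^{2/5}$ and $(b,k)=1$,
$$\sum_{\substack{Q/R<p\le Q\\p\equiv b\ (k)}}\log p=(1+o(1))\frac Q{\varphi(k)}.\tag{6.1}$$

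Put $N=(\log Q)^A$ and $y=(\log Q)^{1/3}$. Let $M$ be the least common multiple of the numbers $2m$, where $m\le N$ is $y$-smooth. Then $\log M\le y\log(2N)$, so (6.1) applies to every modulus up to $MN$.

**A parity formula.** Let $q>N$ be an odd prime and let $n\le N$. Define $\kappa\in[0,2n)$ by $\kappa q\equiv-1\pmod{2n}$. The integer $(1+\kappa q)/n$ is even, lies in $(0,2q)$, and is congruent to $\bar n$ modulo $q$. It is less than $q$ exactly when $\kappa<n$. With $g$ as in Section 5, it follows that
$$(-1)^{n+\bar n}=(-1)^ng\Big(\frac\kappa{2n}\Big).\tag{6.2}$$

**Smooth $n$.** If $n\le N$ is $y$-smooth, (6.2) depends only on the class $b$ of $q$ modulo $M$. Let $b$ range over the odd classes that are $\equiv-1$ modulo the odd part of $M$.

For odd smooth $n>1$ we always have $\kappa=1$, so (6.2) equals $-1$. For even smooth $n$, the value $\kappa$ is uniformly distributed over the odd classes modulo $2n$ that are $\equiv1$ modulo the odd part of $n$. This set is invariant under $\kappa\mapsto\kappa+n$, which changes the sign of (6.2). So each even smooth $n$ contributes $0$ on average over $b$.

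By Dickman's theorem, there are $(\frac12\rho(3A)+o(1))N$ odd $y$-smooth integers up to $N$. We can therefore fix a reduced class $b$ such that, for $q\equiv b\pmod M$,
$$\sum_{\substack{n\le N\\n\ y\text{-smooth}}}(-1)^{n+\bar n}\le-\big(\tfrac12\rho(3A)+o(1)\big)N.\tag{6.3}$$

**The other $n$.** Choose a random prime $q\in(Q/R,Q]$ with $q\equiv b\pmod M$, with probability proportional to $\log q$. Write $n=mw$, where $m$ is $y$-smooth and $w>1$ has no prime factor up to $y$.

The class of $\kappa$ modulo $2m$ is fixed. Its $w$ lifts modulo $2n$ give $w$ equally spaced points $\kappa/(2n)$, on which $g$ has mean $O(1/w)=o(1)$. The proportion of lifts not coprime to $w$ is at most $\sum_{p\mid w}1/p\le3A/y=o(1)$. By (6.1) with $k=Mw$, each of the other lifts occurs with probability $(1+o(1))/\varphi(w)$. Hence (6.2) has expectation $o(1)$, uniformly in these $n$.

Together with (5.2) and (6.3), this shows that some prime $q\in(Q/R,Q]$ has
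$$L(N,q)\ge\big(\tfrac12+\tfrac14\rho(3A)+o(1)\big)N.$$
Since $(\log q)^A=(1+o(1))N$ and $R$ can be arbitrarily large, Theorem 2 follows. ∎

## 7. Proof of Theorem 4

We may assume that $T$ is large. Let $f=1$ or $f=\mu$, and put $\psi(t)=\{t\}-\frac12$. From $\frac12\lfloor t\rfloor(\lfloor t\rfloor+1)=\frac12t^2-t\psi(t)+O(1)$ we get
$$\sum_{mn\le T}mf(n)=\frac{T^2}2\sum_{n\ge1}\frac{f(n)}{n^2}-T\sum_{n\le T}\frac{f(n)}n\psi(T/n)+O(T).\tag{7.1}$$
The left side is $\sum_{n\le T}\sigma(n)$ or $\sum_{n\le T}\varphi(n)$ respectively.

Let $(\log T)^2\le N\le T/(\log T)^{14}$ and $U=T/N$. In Sections 2–5 replace $q$ by $T$, so that $D=\log\log T$. Delete all coprimality conditions, and take $\xi(n)=T/n\bmod1$. We claim that
$$\sum_{n\le N}f(n)\psi(T/n)\ll N\frac{(\log u)^2}u+N\frac{D^2}{\log U}.\tag{7.2}$$
As before, we may assume that $u$ is large.

**Proposition 4 holds for $2\le V\le\min(H,U)$.** Lemmas 1, 3 and 5 do not involve $\xi$, and (2.1) still holds. The only other property of $\xi$ used in Proposition 4 is Lemma 2 with $b=mL$. Here $mHZ\le N$ and $L\le U$, so $bHZ\le T$. By (3.1), it suffices to show that $\Pi\ll(\log T)^5/H$ for such $b$.

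Put $\alpha=(T/b)(1/z-1/z')$. If (3.2) holds, then $x$ divides an integer within $1/2$ of $\alpha$.

- If $|\alpha|>1/2$, there are at most two such integers, and they are nonzero and $O(T)$. This leaves $O(\log T)$ choices for $x$.
- If $|\alpha|\le1/2$, then $|z-z'|\le2bZ^2/T\le2Z/H$.

Therefore
$$\Pi\ll\frac{\log T}{|\mathcal X|}+\frac{Z/H}{|\mathcal Z|}\ll\frac{(\log T)^5}{H},$$
as required.

**Proof of (7.2).** The function $f$ is constant on each cell. By Koksma's inequality and Lemma 1(c), the sum in (7.2) is
$$\ll N/u+\sum_{\mathcal C}|\mathcal C|\operatorname{disc}(\mathcal C).$$
For cells with $H\le U$, take $V=H$ and apply Lemma 5.

For cells with $H>U$, take $V=U$. Write an element of such a cell as $sp_1\cdots p_jn'$, where $p_1,\dots,p_j$ are those $p_i$ that are at most $U$. Then $n'>1$ has no prime factor up to $U$. Since $\log u\le D$,
$$\eta(\mathcal C,U)\le\frac{D^2}{\log U}+\sqrt D\,w_U(p_1,\dots,p_j).$$
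By the upper bound sieve, there are $O(N/(sp_1\cdots p_j\log U))$ choices for $n'$. By (5.1), these cells contribute
$$\ll \frac{N(D^2+\sqrt D\log W)}{\log U}\ll \frac{ND^2}{\log U}.$$
This proves (7.2).

Now apply partial summation, using the trivial bound for $N$ outside the range of (7.2). We obtain
$$\sum_{n\le T}\frac{f(n)}n\psi(T/n)\ll D+\int_2^{T/2}\Big(\frac{D^3}{\log N}+\frac{D^2}{\log(T/N)}\Big)\frac{dN}N\ll D^4.$$
Theorem 4 follows from (7.1). ∎
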